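\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\epsbar}{\overline{\varepsilon}}
\newcommand{\hotimes}{\widehat{\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
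\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Weight one forms and Serre's conjecture]{Forms of parallel weight one and Serre's conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field. The companion forms theorem of Gee and Kassaei gives conditions under which a \emph{modular} mod $p$ representation of $G_F$, unramified at $p$, comes from a Hilbert modular form of parallel weight one. We remove the hypothesis of modularity. To do so we prove Serre's modularity conjecture for $F$ and every prime $p$. The main step shows that the potentially modular compatible systems which are not modular satisfy a trace formula of their own. A parity argument then shows that there are none.
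\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $\rhobar:G_F\to\GL_2(\Fpbar)$ be irreducible and totally odd. One expects $\rhobar$ to come from a mod $p$ Hilbert modular form of parallel weight one and level prime to $p$ exactly when it is unramified above $p$. The condition is known to be necessary; see \cite{DDW} and the references there. Its sufficiency was studied by Gross \cite{Gro} for $F=\Q$, by Gee and Kassaei \cite{GK} for $p$ unramified in $F$, and by Kassaei \cite{Kas} for ramified $p$.

All three results assume that $\rhobar$ is already modular of some weight. Over $\Q$ this assumption is harmless, by the work of Khare--Wintenberger and Kisin \cite{KW,Kis09b}. Over other fields it is the weak form of Serre's conjecture \cite[Conjecture 1.1]{BDJ}. We show that it can be deleted, together with the Taylor--Wiles hypothesis on $\rhobar|_{G_{F(\zeta_p)}}$ made in \cite{GK,Kas}.

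\begin{ithm}\label{thm:A}
Let $p>2$ be prime, let $F$ be a totally real field, and let $\rhobar:G_F\to\GL_2(\Fpbar)$ be continuous, irreducible and totally odd. If $p=5$, assume that the projective image of $\rhobar$ is not conjugate to $\PGL_2(\F_5)$. Suppose that for every $v|p$ the representation $\rhobar|_{G_{F_v}}$ is unramified and $\rhobar(\Frob_v)$ has distinct eigenvalues.

Then $\rhobar\cong\rhobar_f$ for a mod $p$ Hilbert modular eigenform $f$ of parallel weight $1$ and level prime to $p$.
\end{ithm}

The restrictions that remain (on $p=2$, on one image for $p=5$, and on the eigenvalues) are inherited from \cite{GK,Kas}, and we do not address them. They play no part in the following theorem, which occupies nearly all of the paper.

\begin{ithm}\label{thm:B}
Let $F$ be a totally real field and let $p$ be any prime. Every continuous, irreducible, totally odd representation $\rhobar:G_F\to\GL_2(\Fpbar)$ is modular.
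\end{ithm}

For a general $F$ this was known for solvable images, by Langlands and Tunnell, and for certain representations over small finite fields. Taylor \cite{Tay} proved that it holds potentially, that is, after a totally real extension of $F$. The inductive method of \cite{KW} needs base cases which depend on the field; see \cite{DP} for recent work on $\Q(\sqrt{13})$. Our proof has no base case. It also gives the following.

\begin{ithm}\label{thm:C}
Every irreducible, regular, totally odd weakly compatible system of two-dimensional representations of $G_F$ is modular. In particular, abelian varieties of $\GL_2$-type over $F$ are modular, and a Hilbert newform with all weights at least $2$ has a base change to every totally real extension of $F$.
\end{ithm}

We now describe the method. Fix a totally real Galois extension $F_1/F$. Consider the compatible systems over $F$ which are modular over $F_1$ but not over $F$, subject to a few local conditions. There are finitely many of each weight $k$ and level, so we can form the ``trace'' $\Theta_k(f)$ of a Hecke operator $f$ on them. The characters $\chi_k$ of the algebraic representations of $\mathrm{Res}_{F/\Q}\PGL_2$ form a basis of a polynomial ring, so $\chi_k\mapsto\Theta_k(f)$ is a linear functional on polynomials.

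In Section \ref{sec:lifting} we use patching to show that this functional is a $p$-adic measure for almost all $p$. Along the way we prove that, under a Taylor--Wiles hypothesis, a potentially modular lift of a modular $\rhobar$ is modular. Results of that shape were recently obtained by Dieulefait \cite{Die26a,Die26b}, for parallel weights and for weights satisfying a multiplicity condition. We need all even weights, and use the Hattori--Stallings trace to deduce them from weight two.

In Section \ref{sec:trace} we observe that a rational functional of exponential growth which is a $p$-adic measure for almost all $p$ is a finite sum of rational point masses. This is a variant of the P\'olya--Bertrandias rationality criterion (see \cite{Ami}), and rests on the divergence of $\sum_p\log p/(p-1)$. It follows that $\Theta_2(f)$ is a sum of orbital integrals over rational conjugacy classes, as in the Eichler--Selberg trace formula, but with unknown coefficients.

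In Section \ref{sec:serre} we divide this formula by the largest possible power of $2$ and reduce it modulo $2$. As in genus theory, only finitely many quadratic fields survive. This forces one of our systems to be dihedral modulo $2$, and it is then modular by a theorem of Allen \cite{All14}. The argument is in the spirit of the Smith theory of \cite{TV}. Residual images are kept large by a variant of the good dihedral primes of \cite{KW}. This proves Theorem \ref{thm:B} for $p\ge7$, and Theorem \ref{thm:C}. Section \ref{sec:small} treats the small primes, and Section \ref{sec:one} deduces Theorem \ref{thm:A}.

\subsection{Notation}
We write $G_M$ for the absolute Galois group of a field $M$. Galois representations are continuous and unramified almost everywhere. The cyclotomic character is $\varepsilon$, with Hodge--Tate weight $1$. We write $\cO$ for the ring of integers of a finite extension of $\Q_p$, which we enlarge when necessary.

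A two-dimensional $p$-adic representation is \emph{modular} if it is attached to a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. It is \emph{potentially modular} if it becomes modular over a finite totally real Galois extension. A mod $p$ representation is modular if it has a modular lift, or equivalently a modular lift of parallel weight two. We freely use solvable base change and descent, the Jacquet--Langlands correspondence, and local--global compatibility at all finite places.

A \emph{weight} is a tuple $k=(k_\tau)$ of even integers $k_\tau\ge2$, indexed by the embeddings $\tau:F\to\Qbar$. We put $|k|=\sum k_\tau$ and write $2$ for the parallel weight two. Given an embedding $\Qbar\to\Qpbar$, a $p$-adic representation has weight $k$ if it is de Rham with Hodge--Tate weights $\{1-k_\tau/2,k_\tau/2\}$.

For $g\in\PGL_2$ put $x(g)=\tr(g)^2/\det(g)$. The character of
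\[
V_k=\bigotimes\nolimits_\tau\bigl(\Sym^{k_\tau-2}\otimes\det\nolimits^{1-k_\tau/2}\bigr)
\]
is a polynomial $\chi_k$ in the variables $x_\tau=\tau(x)$. The $\chi_k$ form a $\Z$-basis of $\Z[(x_\tau)_\tau]$, and $\chi_2=1$. We put $K_v=\PGL_2(\cO_{F_v})$ and give it volume $1$. A \emph{test function} is a product $f=\bigotimes f_v$ of locally constant, compactly supported, $\Q$-valued functions on the groups $\PGL_2(F_v)$, almost all equal to $1_{K_v}$.

\section{Modularity lifting in all even weights}\label{sec:lifting}

\subsection{}
In this section we show that traces of Hecke operators on potentially modular representations are given by $p$-adic measures. We begin by recalling what is known. Call $\rhobar:G_F\to\GL_2(\Fpbar)$ \emph{good} if $p\ge7$, it is totally odd, and $\rhobar|_{G_{F(\zeta_p)}}$ is irreducible.

Suppose that $\det\rhobar=\epsbar$. For a finite place $v$, let $R_v$ be the universal ring for lifts of $\rhobar|_{G_{F_v}}$ with determinant $\varepsilon$. If $v\nmid p$, a \emph{local component} is a geometrically irreducible component of $R_v[1/p]$; it has dimension $3$. If $v|p$, a local component of weight $k$ is a geometrically irreducible component of one of the potentially semistable quotients of $R_v[1/p]$ of weight $k$; it has dimension $3+[F_v:\Q_p]$ \cite{Kis08}.

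A $\Qpbar$-point of a local component determines an irreducible representation $\pi_v$ of $\PGL_2(F_v)$. We call the point \emph{generic} if $\pi_v$ is infinite-dimensional. Generic points are smooth, and so lie on only one local component \cite{All16}. The generic points of a local component have the same inertial type and monodromy, so $\pi_v|_{K_v}$ is the same for all of them.

\begin{thm}\label{thm:known}
Let $\rhobar$ be good.
\begin{enumerate}
\item There is a lift of $\rhobar$ of weight $2$. For every finite set $T$ of places there is a totally real Galois extension $F'/F$, completely split at $T$, such that $\rhobar|_{G_{F'}}$ is good and modular.
\item If $\rhobar$ is modular, so is every lift of weight $2$. If moreover $p$ is unramified in $F$, so is every crystalline lift whose Hodge--Tate weights are regular and lie in an interval of length $p-2$.
\item Suppose that $\det\rhobar=\epsbar$. Let $S$ be a finite set of finite places containing those above $p$ and those where $\rhobar$ ramifies. Choose a local component at each $v\in S$, of weight $2$ if $v|p$. The universal ring for deformations of determinant $\varepsilon$ which are unramified outside $S$ and lie on the closures of these components is finite over $\cO$ and has a $\Qpbar$-point.
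\end{enumerate}
\end{thm}

Parts (1) and (3) are in \cite[\S\S6--8]{Sno}, following \cite{Tay,KW}. The first assertion of (2) is in \cite[Th\'eor\`eme 3.2.2]{BD}. The second is \cite[Theorem 4.2.1 and Lemma 1.4.3]{BLGGT}, applied over a quadratic CM extension. Here one uses that $\rhobar$ has a potentially Barsotti--Tate modular lift, which is potentially diagonalizable by \cite[Lemma 4.4.1]{GKi}. Note that by (1) and (2), every lift of weight $2$ of a good representation is potentially modular.

\begin{lemma}\label{lem:systems}
Let $\rho$ be potentially modular, say over $F'$.
\begin{enumerate}
\item It belongs to a compatible system with irreducible members. At each finite place $v$, the Weil--Deligne representations of all the members correspond to a single generic representation $\pi(\rho)_v$, defined over $\Qbar$. This is a local component of a Hilbert modular form over a field between $F$ and $F'$.
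\item Let $F_1/F$ be a finite totally real extension and $T$ a finite set of places of $F_1$. Then $\rho$ is modular over some totally real Galois extension of $F_1$ which is completely split at $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compatible system is constructed by Brauer's theorem, as in \cite{Die04} and \cite[Theorem 5.5.1]{BLGGT}. It is modular over the fixed field of a decomposition group at $v$ in $\Gal(F'/F)$, because that group is solvable. This gives (1).

The members remain irreducible over $F_1$. Indeed they are pure and regular, while algebraic characters of a totally real field have parallel weight. By \cite[Proposition 5.3.2]{BLGGT}, their reductions over $F_1$ are good for a set of residue characteristics $\ell$ of density one. Choose a large such $\ell$, add the places above it to $T$, and apply parts (1) and (2) of Theorem \ref{thm:known}.
\end{proof}

By enlarging $T$ one can make the extension in (2) linearly disjoint from any given finite extension.

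\subsection{}
For the rest of this section, assume that $[F:\Q]$ is even, that $p$ is unramified in $F$, and that $\rhobar$ is good with determinant $\epsbar$. Put $F_p=F\otimes\Q_p$. Let $\cP_k(\rhobar)$ be the set of isomorphism classes of potentially modular lifts of $\rhobar$ of weight $k$ and determinant $\varepsilon$.

\begin{thm}\label{thm:padic}\leavevmode
\begin{enumerate}
\item If $\rhobar$ is modular, then so is every element of $\cP_k(\rhobar)$.
\item Let $f=f_p\otimes f^p$ be a test function. For each $k$ only finitely many $\rho\in\cP_k(\rhobar)$ have $\pi(\rho)(f)\neq0$. There is a constant $c$ such that, for every finitely supported family $(b_k)$ in $\Qpbar$,
\[
\Bigl|\sum_k b_k\sum_{\rho\in\cP_k(\rhobar)}\tr\pi(\rho)(f)\Bigr|_p\le c\sup_{g\in\supp f_p}\Bigl|\sum_kb_k\chi_k(x(g))\Bigr|_p .
\]
\end{enumerate}
\end{thm}

The proof takes up the rest of the section. Fix $S$ as in Theorem \ref{thm:known}(3). Fix $U=\prod U_v$, where $U_v=K_v$ for $v\notin S$ and $U_v$ is a proper principal congruence subgroup for $v\in S$. Write $U=J\times U^p$, so that $J\subset\PGL_2(F_p)$ is a pro-$p$ group. We take $S$ large and $U$ small enough that the following hold.
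\begin{itemize}
\item Some element of $\cP_2(\rhobar)$ has $\pi(\rho)^U\ne0$.
\item For (1), the given $\rho$ has $\pi(\rho)^U\neq0$.
\item For (2), $f$ is bi-invariant under $U$, and $f_v=1_{K_v}$ for $v\notin S$.
\end{itemize}

Let $R^{\mathrm{loc}}=\hotimes_{v\in S}R_v$. We use the standard presentation of a global deformation ring \cite[Proposition 4.1.5]{Kis07}. It gives a power series ring $A$ over $R^{\mathrm{loc}}$, in $g$ variables say, and elements $y_1,\dots,y_h$ of its maximal ideal, where $h=g+3|S|+[F:\Q]$. The quotient $A/(y_1,\dots,y_h)$ is the universal ring for deformations of $\rhobar$ of determinant $\varepsilon$ which are unramified outside $S$. (The $y_i$ are the relations together with the framing variables.) We regard $A$ as an algebra over $\Lambda=\cO[[y_1,\dots,y_h]]$.

A \emph{component of weight $k$} is the closure in $\Spec A$ of the preimage of a product of local components, of weight $k$ above $p$. It is irreducible of dimension $h+1=\dim\Lambda$. For such a component $C$, write $\pi_C$ for the representation of $\prod_{v\in S}K_v$ attached to its generic points. Theorem \ref{thm:known}(3) shows that components of weight $2$ are finite over $\Lambda$.

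If $C$ is finite over $\Lambda$, let $\tr_C:A\to\Lambda$ be given by the trace of the extension of function fields. These extensions are separable. Hence the maps $\tr_C$ for distinct $C$ are linearly independent, and so are their tensor products.

\subsection{}
Call a totally real Galois extension $F'/F$ \emph{admissible} if $S$ splits completely in it and $\rhobar|_{G_{F'}}$ is good and modular. Such extensions exist. Fix one, of degree $n$, and number the places above each $v\in S$ from $1$ to $n$. A weight for $F'$ is then a tuple $\bk=(k_1,\dots,k_n)$ of weights for $F$.

Let $D$ be the totally definite quaternion algebra over $F'$ which is split at all finite places. Since $p\ge7$ is unramified in $F'$, the group $D^\times/F'^\times$ has no element of order $p$. Apply Taylor--Wiles--Kisin patching to its completed homology, localised at $\rhobar$, with tame level given by $U_v$ above each $v\in S$ prime to $p$ and maximal elsewhere. As in \cite[\S2]{CEG} and \cite[\S9]{Sch} we obtain:
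\begin{itemize}
\item a power series ring $S_\infty$ over $\cO$, a power series ring $R_\infty$ over $(R^{\mathrm{loc}})^{\hotimes n}$, and a map $S_\infty\to R_\infty$;
\item an $R_\infty$-module $M$, with commuting actions of $\PGL_2(F_p)^n$ and of the Hecke algebras at the other places above $S$, which is finite free over $S_\infty[[J^n]]$.
\end{itemize}
Modulo the augmentation ideal of $S_\infty$, the module $M$ is the localised completed homology. Adjoining variables to all three objects, we may assume that $R_\infty=A^{\hotimes n}[[z]]$ for a finite set of variables $z$. Put $\Lambda'=\Lambda^{\hotimes n}[[z]]$. The numerical coincidence of the Taylor--Wiles method says that $\dim S_\infty=\dim\Lambda'$.

If $W$ is a continuous representation of $J^n$ on a finite $\cO$-module, put $M(W)=M\otimes_{\cO[[J^n]]}W$. This is exact in $W$. Given components $C_i$ of weights $k_i$, write $\bC$ for the closed subset of $\Spec R_\infty$ defined by $C_1\times\dots\times C_n$, and put $\pi_\bC=\bigotimes\pi_{C_i}$.

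\begin{lemma}\label{lem:patched}
Let $W$ be a lattice in $V_\bk\otimes\sigma$, where $\sigma$ is a smooth representation of $J^n$.
\begin{enumerate}
\item The module $M(W)$ is zero or Cohen--Macaulay of dimension $\dim\Lambda'$. Its support is a finite union of sets $\bC$ of weight $\bk$.
\item Put $r=\dim(\pi_\bC\otimes\sigma)^{U^n}$. Then $\bC$ lies in the support if and only if $r\ne0$ and some lift of $\rhobar|_{G_{F'}}$ lying on $\bC$, of determinant $\varepsilon$ and unramified outside $S$, is modular. In that case all such lifts are modular, and $M(W)$ is free of rank $r$ over the local ring of $\bC$ at each generic $\Qpbar$-point.
\item Let $\sigma$ be trivial, and take a generic $\Qpbar$-point of the support, with associated representation $\pi$ at the places above $S$. The fibre of $M(W)$ at this point is the Hecke module $\pi^{U^n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
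These are the usual properties of patched modules; compare \cite[\S4]{CEG}. The module $M(W)$ is patched from spaces of classical forms of fixed weight and fixed level above $S$. So it satisfies every identity, between local Hecke operators and elements of $(R^{\mathrm{loc}})^{\hotimes n}$, that holds on all of these spaces. By local--global compatibility it is therefore a module over the reduced ring of a finite union of sets $\bC$. It is also finite free over $S_\infty$. This gives (1).

Each $\bC$ in the support surjects onto $\Spec S_\infty$. The $\Qpbar$-points of the support above the augmentation are exactly the modular lifts which occur in this weight and level. They are generic, so they are smooth points and lie on only one $\bC$. At smooth points $M(W)$ is locally free, by the Auslander--Buchsbaum formula. At a modular point its rank is $r$, by multiplicity one. This gives (2).

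For (3), an element of the Bernstein centre acts on the irreducible representations with $U_v$-fixed vectors by a polynomial in the traces of the Weil--Deligne representation. These traces are interpolated by elements of $R_v[1/p]$; for $v|p$ this is \cite[Theorem 2.5.5]{Kis08}. So the Bernstein centre acts on the fibre as it does on $\pi$. This determines the constituents of the fibre, except at a place where $\pi_v$ is the twist of the Steinberg representation by a character $\eta$. There $\eta\circ\det$ might also occur. But the part of $M(W)[1/p]$ on which $K_v$ acts by $\eta\circ\det$ is supported on components with zero monodromy, so it does not occur. Comparing dimensions by (2) completes the proof.
\end{proof}

Theorem \ref{thm:known}(2) and (3), applied over $F'$, show that in weight $2$ every $\bC$ with $r\ne0$ lies in the support.

\begin{lemma}\label{lem:free}
The module $M$ is finite free over $\Lambda'[[J^n]]$.
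\end{lemma}

\begin{proof}
Let $W$ be a lattice in a smooth representation. Then $M(W)$ is supported in weight $2$, so it is finite over $\Lambda'$. It is Cohen--Macaulay of dimension $\dim\Lambda'$, so it is free. The reduction of $W$ is a successive extension of trivial representations. Hence the rank of $M(W)$ is $m\cdot\mathrm{rank}\,W$, where $m$ is the rank of $M(\cO)$. By Nakayama's lemma there is a surjection $\Lambda'[[J^n]]^m\to M$. By comparing ranks, it becomes an isomorphism on tensoring with the group ring of any finite quotient of $J^n$.
\end{proof}

\subsection{}
We next show that the support of $M$ in every weight is determined by weight $2$. We use $V_\bk$ also to denote a $J^n$-stable lattice.

\begin{lemma}\label{lem:product}
There are rational numbers $b(C)\ge0$, indexed by the components of all weights and independent of the admissible extension $F'$, such that the rank of $M(V_\bk)$ along any $\bC$ of weight $\bk$ is $b(C_1)\cdots b(C_n)$.
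\end{lemma}

\begin{proof}
For $t\in A$, define a linear functional $\nu_t$ on the locally constant class functions on $J$ by its values on smooth characters:
\[
\nu_t(\tr\sigma)=\sum_{C\text{ of weight }2}\dim(\pi_C\otimes\sigma)^U\cdot\tr_C(t).
\]
This does not involve $F'$. By our choice of $U$, the number $\nu_1(1)$ is a positive integer.

Now let $\mathbf t=t_1\otimes\dots\otimes t_n\in R_\infty$. By Lemma \ref{lem:free} it acts on $M$ by a matrix over $\Lambda'[[J^n]]$. The sum of the diagonal entries is a $\Lambda'$-valued measure $\nu'_{\mathbf t}$ on $J^n$, and for every lattice $W$ we have
\[
\tr_{\Lambda'}\bigl(\mathbf t\mid M(W)\bigr)=\int_{J^n}\tr W\,d\nu'_{\mathbf t}.
\]
For smooth $W$ we know the rank of $M(W)$ along every $\bC$. We deduce that
\begin{equation}\label{eq:product}
\nu'_{\mathbf t}(\phi_1\otimes\dots\otimes\phi_n)=\nu_{t_1}(\phi_1)\otimes\dots\otimes\nu_{t_n}(\phi_n)
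\end{equation}
for all locally constant class functions $\phi_i$.

Taking $t_i=1$ and $\phi_i=1$ for $i>1$ shows that $\nu_t$ is bounded. So it extends uniquely to uniform limits of locally constant class functions, and \eqref{eq:product} continues to hold for these. The character $\chi_k$ is such a limit, because it is a continuous function of $x(g)$. Let $r(\bC)$ be the rank of $M(V_\bk)$ along $\bC$. If $r(\bC)\ne0$ then each $C_i$ is finite over $\Lambda$, by Lemma \ref{lem:free}. We obtain
\[
\sum_\bC r(\bC)\,\tr_{C_1}(t_1)\otimes\dots\otimes\tr_{C_n}(t_n)=\nu_{t_1}(\chi_{k_1})\otimes\dots\otimes\nu_{t_n}(\chi_{k_n}).
\]
Take $t_i=1$ and $k_i=2$ for $i>1$. Then $\nu_t(\chi_k)=\sum_Cb(C)\tr_C(t)$, a finite sum over components of weight $k$ with rational coefficients $b(C)\ge0$. By linear independence these coefficients are determined by the $\nu_t$, so they do not depend on $F'$. Substituting back, and using linear independence again, gives $r(\bC)=\prod b(C_i)$.
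\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:padic}]
Let $\rho$ be a lift of weight $k$ and determinant $\varepsilon$, unramified outside $S$. Suppose that $\rho$ lies on a component $C$ with $b(C)>0$. By Lemmas \ref{lem:product} and \ref{lem:patched}(2), applied to $C\times\dots\times C$, it is modular over every admissible $F'$, and $\pi(\rho)^U\neq0$.

Conversely, suppose that $\rho$ is potentially modular and $\pi(\rho)^U\ne0$. By Lemma \ref{lem:systems}(2) it is modular over some admissible $F'$. So the component $C$ through it has $b(C)^n>0$. If $\rhobar$ is modular then $F$ is itself admissible, and (1) follows.

For (2), fix an admissible $F'$ and let $N$ be the quotient of $M$ by the variables of $\Lambda'$. It is finite free over $\cO[[J^n]]$, and retains the actions of $\PGL_2(F_p)^n$ and of the Hecke algebras. Let $\bk=(k,2,\dots,2)$. By what we have just shown, the finite-dimensional space $N(V_\bk)\otimes\Qpbar$ is supported exactly on the tuples $(\rho_1,\dots,\rho_n)$ with $\rho_i\in\cP_{k_i}(\rhobar)$ and $\pi(\rho_i)^U\ne0$.

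The tangent space at $\rho_i$ of the fibre of its component over $\Lambda$ lies in the geometric Selmer group of $\ad^0\rho_i$. This group vanishes over $F'$ by \cite{All16}, because $\rho_i|_{G_{F'}}$ is modular with good reduction. Hence it vanishes over $F$. So the variables of $\Lambda'$ generate the maximal ideal of the local ring of $\bC$ at each of our tuples. Lemma \ref{lem:patched}(3) now gives
\[
N(V_\bk)\otimes\Qpbar\cong\bigoplus\pi(\rho_1)^U\otimes\dots\otimes\pi(\rho_n)^U .
\]
Let $f$ act through the first factor. Its trace is $\sum_{\rho\in\cP_k(\rhobar)}\tr\pi(\rho)(f)$, multiplied by a positive integer which does not depend on $k$.

We compute this trace in a second way. Regard $N$ as a right module, with basis $e_1,\dots,e_m$ over $\cO[[J^n]]$. Write $\supp f_p=\coprod_jJg_j$, with $g_j$ placed in the first factor. Up to a fixed scalar, $f$ acts on $N(V_\bk)[1/p]$ by
\[
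e_i\otimes w\longmapsto\sum_jf_p(g_j)\,(e_if^p)g_j^{-1}\otimes g_jw .
\]
Write $(e_if^p)g_j^{-1}=\sum_le_l\lambda_{ijl}$. The $\lambda_{ijl}\in\cO[[J^n]][1/p]$ are bounded measures which do not depend on $k$. The trace is
\[
\sum_{i,j}f_p(g_j)\int_{J^n}\chi_k(x(h_1g_j))\,d\lambda_{iji}(h_1,\dots,h_n).
\]
Since $h_1g_j\in\supp f_p$, this proves (2). (The choice between left and right actions is immaterial: representations of $\PGL_2$ are self-dual, and $x(g^{-1})=x(g)$.)
\end{proof}

\section{A trace formula}\label{sec:trace}

\subsection{}
In this section we combine the estimates of Theorem \ref{thm:padic} for varying $p$. The tool is the following lemma.

\begin{lemma}\label{lem:rational}
Let $\mu:\Q[y_1,\dots,y_d]\to\Q$ be linear. Suppose that:
\begin{enumerate}
\item there is an integer $N\ge1$ such that $N^{|m|+1}\mu(y^m)\in\Z$ and $|\mu(y^m)|\le N^{|m|+1}$ for every monomial $y^m$;
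\item for almost all primes $p$ there is a constant $c_p$ such that $|\mu(P)|_p\le c_p\sup_{\Z_p^d}|P|_p$ for all $P$.
\end{enumerate}
Then $\mu$ is a finite linear combination of evaluations at points of $\Q^d$. If for some $p$ a bound as in (2) holds with $\Z_p^d$ replaced by a compact set $\Omega\subset\Q_p^d$, then the points which occur lie in $\Omega$.
\end{lemma}

\begin{proof}
Replace $y_i$ by $Ny_i$ and $\mu$ by $N\mu$. Then (2) still holds, $\mu(\Z[y])\subset\Z$, and $|\mu(P)|\le R\|P\|$ for some $R\geq1$. Here $\|\sum a_my^m\|=\sum|a_m|R^{|m|}$, a submultiplicative norm.

Choose a finite set $\Pi$ of primes satisfying (2) such that
\[
s:=\sum_{p\in\Pi}\frac{\log p}{p-1}>\log R .
\]
Let $d_j$ be the $\Pi$-part of $j!$. In the space of real polynomials in one variable of degree at most $n$, consider the lattice spanned by the $y(y-1)\cdots(y-j+1)/d_j$ for $0\le j\le n$. Its covolume is $\exp(-sn^2/2+o(n^2))$. The ball $\|P\|\le1/2$ has volume $\exp(-n^2\log R/2+o(n^2))$. By Minkowski's theorem, for large $n$ the lattice contains some $P\neq0$ with $\|P\|\le1/2$. This polynomial is integer-valued, so it is not constant. Its coefficients are integral outside $\Pi$.

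The products $Q=\prod_iy_i^{m_i}P(y_i)^{n_i}$ with $m_i<\deg P$ form a basis of $\Q[y]$. The numbers $\mu(Q)$ are integral outside $\Pi$, and satisfy $|\mu(Q)|_p\le c_p$ for $p\in\Pi$. So they have a common denominator. They are also $O(2^{-\sum n_i})$. Hence they vanish once $\sum n_i\ge n_0$, for some $n_0$. Thus $\mu$ kills the ideal generated by the $P(y_i)^{n_0}$.

Let $I$ be the largest ideal killed by $\mu$, and let $B=\Q[y]/I$. This algebra is finite-dimensional, and its dual is spanned by the functionals $\mu(Q\,\cdot)$. So for $p$ as in (2), the map $\Q_p[y]\to B\otimes\Q_p$ is continuous for the supremum norm on $\Z_p^d$. By Mahler's theorem it extends to a continuous surjection from the algebra of continuous functions on $\Z_p^d$. The idempotents span a dense subspace of that algebra, so $B\otimes\Q_p$ is a product of copies of $\Q_p$. As this holds for almost all $p$, the algebra $B$ is a product of copies of $\Q$.

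For the last assertion, suppose that a point outside $\Omega$ occurs. Approximate its characteristic function by polynomials, uniformly on the union of $\Omega$ and the support of $\mu$. This contradicts the bound.
\end{proof}

\subsection{}\label{sub:setup}
Suppose that $[F:\Q]$ is even. We fix the following data:
\begin{itemize}
\item a totally real Galois extension $F_1/F$;
\item a finite place $u_0\nmid2$ of $F$ which splits completely in $F_1$;
\item a finite set of rational primes containing $2$, $3$, $5$, the prime below $u_0$ and the primes ramified in $F_1$, and the set $S_0$ of places of $F$ above them;
\item a compact open subgroup $U_v\subset K_v$ for each $v\in S_0$ with $v\nmid2$ and $v\ne u_0$.
\end{itemize}
Let $\pi=\bigotimes\pi_v$ be a generic irreducible representation of $\PGL_2(\A_F^\infty)$. Put $e(\pi)=\prod_{v\in S_0}e_v(\pi_v)$, with factors defined as follows.
\begin{itemize}
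\item For $v|2$, the factor $e_v$ is $1$ on the Steinberg representation, $-1$ on its unramified quadratic twist, and $0$ otherwise.
\item The factor $e_{u_0}$ is $1$ if the conductor exponent is $3$, and $0$ otherwise.
\item At the other places of $S_0$, we put $e_v=\dim\pi_v^{U_v}$.
\end{itemize}

We will use the Euler--Poincar\'e function $\mathrm{EP}_v$ of \cite{Kot}. Its trace is $-1$ on the Steinberg representation and $0$ on all other generic irreducible representations. Its orbital integrals at regular elliptic elements equal $1$, when the centraliser has volume $1$.

Each $e_v$ is the trace of a local test function. For $v|2$, use the difference of $\mathrm{EP}_v$ and its twist. At $u_0$, use $\mathbf e_3-2\mathbf e_2+\mathbf e_1$, where $\mathbf e_j$ is the idempotent of $K_0(u_0^j)$.

Consider the compatible systems over $F$ of weight $k$ and determinant $\varepsilon$ which are modular over $F_1$ but \emph{not} over $F$. Let $\cC_k$ be the set of representations $\pi$ attached to them by Lemma \ref{lem:systems} for which $e(\pi)\ne0$. An element $\sigma$ of $\Gal(\Qbar/\Q)$ carries $\cC_k$ to $\cC_{\sigma k}$.

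An irreducible representation of $G_{F_1}$ has at most $[F_1:F]$ extensions to $G_F$. So the number of $\pi\in\cC_k$ of a given level is finite, and is bounded by a polynomial in $|k|$. For a test function $f$ on the places outside $S_0$, we may therefore put
\[
\Theta_k(f)=\sum_{\pi\in\cC_k}e(\pi)\prod_{u\notin S_0}\tr\pi_u(f_u).
\]

\begin{lemma}\label{lem:irreducible}
Let $\pi\in\cC_k$, and let $p$ be a prime not below $u_0$. Every mod $p$ representation $\rhobar$ attached to $\pi$ is irreducible on $G_{F_1(\zeta_p)}$.
\end{lemma}

\begin{proof}
The representation $\pi_{u_0}$ has trivial central character and conductor exponent $3$. So it is supercuspidal, and its parameter has Swan conductor $1$. The Swan conductor is unchanged by reduction modulo $p$ and by unramified base change. Suppose that $\rhobar$ were reducible over $F_1(\zeta_p)$. The product of its two characters is unramified above $u_0$, so they have the same Swan conductor. That of $\rhobar$ would then be even.
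\end{proof}

For $x\in F\smallsetminus\{0,4\}$, let $L_x=F[X]/(X^2-xX+x)$. Let $\gamma_x\in\PGL_2(F)$ be the class of a matrix with this characteristic polynomial. For each place $u$, the set of $g\in\PGL_2(F_u)$ with $x(g)=x$ is the conjugacy class of $\gamma_x$. The centraliser of $\gamma_x$ is $(L_x\otimes F_u)^\times/F_u^\times$, and we give its maximal compact subgroup volume $1$. Let $O_x(f_u)$ be the resulting orbital integral, and put $O_x(f)=\prod_{u\notin S_0}O_x(f_u)$.

\begin{thm}\label{thm:trace}
There are rational numbers $c_x$, for $x\in F\smallsetminus\{0,4\}$, with the following properties.
\begin{enumerate}
\item Suppose that some factor of $f$ vanishes wherever $x(g)\in\{0,4\}$. Then
\[
\Theta_2(f)=\sum_xc_xO_x(f),
\]
and only finitely many terms are nonzero.
\item If $c_x\ne0$, then $L_x$ is a field and $L_x/F$ is ramified at every place above $2$.
\end{enumerate}
\end{thm}

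\begin{proof}
Let $y_1,\dots,y_d$ be the coordinates on $F$ with respect to a $\Z$-basis of $\cO_F$. Then $\Qbar[y]=\Qbar[(x_\tau)_\tau]$. For any test function $f$, define a functional $\mu_f$ on this ring by $\mu_f(\chi_k)=\Theta_k(f)$. It commutes with $\Gal(\Qbar/\Q)$, so it maps $\Q[y]$ to $\Q$. We check the hypotheses of Lemma \ref{lem:rational}.

Let $\pi\in\cC_k$. By Lemma \ref{lem:systems}, each $\pi_u$ is a local component of an automorphic form on a definite quaternion algebra over a subfield of $F_1$, with weights among the $k_\tau$. It is therefore unitary, so $\tr\pi_u(f_u)$ is bounded under all complex embeddings. Moreover $f_u$ preserves the natural lattice of such forms, up to a fixed scalar and a power of the residue characteristic of $u$ with exponent $O(|k|)$.

It follows that all conjugates of $\Theta_k(f)$ grow at most polynomially in $|k|$. It also follows that there are integers $N_0,N_1\geq1$, with $N_1$ odd, such that
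\begin{equation}\label{eq:integral}
N_0N_1^{|k|}\Theta_k(f)\quad\text{is an algebraic integer for all }k.
\end{equation}
A monomial $y^m$ is a combination of the $\chi_k$ with $|k|=O(|m|+1)$. The sizes and denominators of the coefficients grow at most exponentially in $|m|$. This gives the first hypothesis.

Now let $p$ be a prime not below $S_0$, and fix $\Qbar\to\Qpbar$. Let $\mathcal B$ be the set of mod $p$ representations attached to those $\pi\in\bigcup_k\cC_k$ on which $f$ is nonzero. Only finitely many mod $p$ systems of eigenvalues of a given tame level occur over $F_1$, so $\mathcal B$ is finite.

Let $\rhobar\in\mathcal B$. By Lemma \ref{lem:irreducible} it is good, both over $F$ and over $F_1$. By Theorem \ref{thm:padic}(1) it is not modular, since it has a potentially modular lift which is not modular. So no element of any $\cP_k(\rhobar)$ is modular. On the other hand $\rhobar|_{G_{F_1}}$ is modular. So every element of $\cP_k(\rhobar)$ is modular over $F_1$, by Lemma \ref{lem:systems}(2) and Theorem \ref{thm:padic}(1) over $F_1$. Therefore
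\[
\Theta_k(f)=\sum_{\rhobar\in\mathcal B}\ \sum_{\rho\in\cP_k(\rhobar)}\tr\pi(\rho)(f_{S_0}\otimes f),
\]
where $f_{S_0}$ is the test function with trace $e$. Theorem \ref{thm:padic}(2) now gives
\[
|\mu_f(P)|_p\le c_p\sup_{g\in\supp f_p}|P(x(g))|_p .
\]
For almost all $p$ we have $x(\supp f_p)\subset\cO_F\otimes\Z_p$. This is the second hypothesis.

We conclude that $\mu_f(P)=\sum_{x\in F}D_x(f)P(x)$, a finite sum. By the last assertion of Lemma \ref{lem:rational}, we have $D_x(f)=0$ unless $x\in x(\supp f_u)$ for every $u\notin S_0$. Each $D_x$ extends to a conjugation-invariant distribution, because each $\Theta_k$ does. For $x\ne0,4$ it is supported, in each variable, on the closed conjugacy class of $\gamma_x$. An invariant distribution on a homogeneous space is unique up to a scalar, and $O_x(1_{K_u})=1$ for almost all $u$. Hence $D_x=c_xO_x$ for some $c_x$. Taking $P=1$ proves (1).

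For (2), suppose that $c_x\neq0$, and choose $f$ with $D_x(f)\ne0$. By \eqref{eq:integral}, $\mu_f$ is $2$-adically bounded on $\Z[(x_\tau)_\tau]$. Apply it to the polynomials $Qx_\tau^m$, where $Q$ vanishes on the support of $\mu_f$ except at $x$, and let $m\to\infty$. We find that $x$ is integral at each $v|2$.

Fix $v|2$. By weak approximation there is a totally even quadratic Hecke character $\eta$ which is unramified and nontrivial at $v$, and trivial at the other places of $S_0$. Twisting by $\eta$ permutes $\cC_k$ and changes the sign of $e$. So $\Theta_k(f\cdot\eta\circ\det)=-\Theta_k(f)$ for all $k$, and the same holds for $D_x$. Since $\det\gamma_x=x$, this gives $\prod_{u\notin S_0}\eta_u(x)=-1$. By reciprocity $\eta_v(x)=-1$. Thus $\ord_v(x)$ is odd and positive, and the Newton polygon of $X^2-xX+x$ shows that $v$ ramifies in $L_x$.
\end{proof}

\section{Serre's conjecture for $p\ge7$}\label{sec:serre}

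\subsection{}
In this section we reduce the trace formula modulo $2$. We need the following special case of the main theorem of \cite{All14}.

\begin{thm}[Allen]\label{thm:allen}
Let $\rho:G_F\to\GL_2(\Qbar_2)$ have determinant $\varepsilon$. Suppose that for each $v|2$ the representation $\rho|_{G_{F_v}}$ has an unramified one-dimensional quotient. Suppose also that $\rhobar$ is irreducible, and is induced from a quadratic extension in which some place above $2$ does not split. Then $\rho$ is modular.
\end{thm}

\begin{prop}\label{prop:key}
Let $[F:\Q]$ be even, and let $\rho_0$ be potentially modular of weight $2$ and determinant $\varepsilon$. Suppose that $\pi(\rho_0)_v$ is an unramified twist of the Steinberg representation for all $v|2$, and that $\pi(\rho_0)_{u_0}$ has conductor exponent $3$ for some $u_0\nmid2$. Then $\rho_0$ is modular.
\end{prop}

\begin{proof}
Suppose not, and put $\pi_0=\pi(\rho_0)$. By Lemma \ref{lem:systems} we can choose the data of \S\ref{sub:setup} so that $\pi_0\in\cC_2$ and $\pi_0$ is unramified outside $S_0$.

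Fix a place $u_1\notin S_0$ and an element $\lambda\ne0,\pm1$ of its residue field. Let $\Omega\subset K_{u_1}$ be the set of elements whose reduction is conjugate to $\mathrm{diag}(\lambda,1)$. On $\Omega$ we have $x(g)\ne0,4$. Let $T_u$ be the usual spherical Hecke operator at $u$. Call a test function $f$ \emph{allowed} if:
\begin{itemize}
\item $f_{u_1}$ is $\Z$-valued and supported on $\Omega$;
\item every other $f_u$ either equals $\mathrm{EP}_u$ or lies in $\Z[T_u]$.
\end{itemize}
Theorem \ref{thm:trace}(1) applies to every allowed $f$.

\emph{Step 1: normalisation.} The rational numbers $\Theta_2(f)$, for allowed $f$, have $2$-adic valuations bounded below. Indeed, in weight $2$ the traces of the factors away from $u_1$ are algebraic integers. At $u_1$ the only denominator is the index of a principal congruence subgroup in $K_{u_1}$, and its $2$-part is bounded.

These numbers are not all zero. The trace of $1_\Omega$ on $\pi_{0,u_1}$ is twice the volume of $\Omega$. The finitely many $\pi\in\cC_2$ of the relevant level have distinct systems of eigenvalues for the $T_u$, and distinct systems are linearly independent. So we may define $a$ to be the minimum of $\ord_2\Theta_2(f)$ over all allowed $f$.

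Each single term of the trace formula satisfies the same bound:
\begin{equation}\label{eq:term}
\ord_2\bigl(c_xO_x(f)\bigr)\ge a\qquad\text{for all $x$ and all allowed $f$.}
\end{equation}
To see this, multiply $f_{u_1}$ by the characteristic function of the set where $x(g)$ lies in a small disc around $x$. The result $f'$ is allowed. The sum in Theorem \ref{thm:trace} is finite, so $\Theta_2(f')=c_xO_x(f)$ if the disc is small enough.

\emph{Step 2: parity.} Let $f$ be allowed, and let $u\ne u_1$ be a place with $f_u\in\Z[T_u]$. We claim that $\ord_2(c_xO_x(f))>a$ in each of the following cases:
\begin{enumerate}
\item[(i)] $u$ ramifies in $L_x$;
\item[(ii)] $u$ is inert in $L_x$ and $f_u\in T_u\Z[T_u]$.
\end{enumerate}
In both cases the centraliser of $\gamma_x$ at $u$ is compact. Let $f'$ be obtained from $f$ by replacing $f_u$ by $\mathrm{EP}_u$. Then $f'$ is allowed, and $O_x(f)=O_x(f_u)O_x(f')$. By \eqref{eq:term} it suffices to show that $O_x(f_u)$ is an even integer.

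Regard $f_u$ as a function of the distance $d$ in the Bruhat--Tits tree. Then
\[
O_x(f_u)=\sum_yf_u\bigl(d(y,\gamma_xy)\bigr),
\]
a finite sum over the vertices. In case (i), a uniformiser of $L_x\otimes F_u$ commutes with $\gamma_x$ and exchanges the two types of vertices. So the two types contribute equally.

In case (ii) the centraliser fixes a vertex, and acts transitively on each sphere around it. The spheres of positive radius have even cardinality, because the order $q_u$ of the residue field is odd. So $O_x(f_u)\equiv f_u(0)\pmod2$. If $f_u=T_ut$, then $f_u(0)=(q_u+1)t(1)$ is even. This proves the claim.

\emph{Step 3: a dihedral congruence.} Choose an allowed $f$ with $\ord_2\Theta_2(f)=a$. Let $S$ consist of $S_0$, the place $u_1$, and the places where $f_u=\mathrm{EP}_u$. Let $f_S$ be the product of the factors of $f$ at $S\smallsetminus S_0$, and let $\T=\Z[T_u:u\notin S]$. The map
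\[
\Phi:\T\to\F_2,\qquad\Phi(t)=2^{-a}\Theta_2(f_S\otimes t)\bmod2
\]
is additive and nonzero.

There are finitely many quadratic extensions of $F$ which are unramified at the finite places outside $S$ and ramified at all places above $2$. Call them $L_1,\dots,L_m$. Let $I_j\subset\T$ be the ideal generated by the $T_u$ with $u$ inert in $L_j$.

The product $I_1\cdots I_m$ is spanned by monomials $t$ which are divisible, for each $j$, by some $T_u$ with $u$ inert in $L_j$. Consider a nonzero term in the trace formula for $f_S\otimes t$. If $L_x$ is ramified at a finite place outside $S$, then (i) applies. Otherwise $L_x$ is one of the $L_j$, by Theorem \ref{thm:trace}(2), and (ii) applies. Hence $\Phi$ kills $I_1\cdots I_m$. In particular $m\ge1$.

Let $\pi_1,\dots,\pi_r$ be the elements of $\cC_2$ which are unramified outside $S$ and on which $f_S$ has nonzero trace. Let $\mathfrak p_i\subset\T$ be the kernel of the system of eigenvalues of $\pi_i$. Then $\Phi$ also kills $2\T$ and $\bigcap\mathfrak p_i$. Since $\Phi\neq0$, the sum of these three ideals is proper. So some maximal ideal of $\T$ contains $2$, one of the $\mathfrak p_i$, and one of the $I_j$.

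This maximal ideal gives a $2$-adic representation $\rho$ attached to $\pi_i$ such that $\tr\rhobar$ vanishes outside $G_{L_j}$. Then $\rhobar(G_{L_j})$ does not span the matrix algebra, so $\rhobar|_{G_{L_j}}$ is reducible. By Lemma \ref{lem:irreducible}, $\rhobar$ is irreducible, so it is induced from $L_j$. At each $v|2$ the representation $\pi_{i,v}$ is an unramified twist of the Steinberg representation. As $\rho$ has weight $2$, it has an unramified quotient there. By Theorem \ref{thm:allen}, $\rho$ is modular. This contradicts $\pi_i\in\cC_2$.
\end{proof}

\subsection{}
We now reduce the general case to Proposition \ref{prop:key}. Recall first that Theorem \ref{thm:B} is known for every $p$ when $\rhobar$ has solvable image. In that case $\rhobar$ has a totally odd lift with finite solvable image. For odd $p$ this follows from the Fong--Swan theorem. For $p=2$ one lifts the inducing character and corrects its signs at infinity by a quadratic character. The theorem of Langlands and Tunnell then gives a form of weight one, which is congruent to a form of higher weight.

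\begin{prop}\label{prop:large}
Theorem \ref{thm:B} holds for $p\ge7$.
\end{prop}

\begin{proof}
We may assume that $\rhobar$ has non-solvable image. It is then good over every solvable totally real extension of $F$. Let $\rho$ be a lift of weight $2$. If $\rhobar$ is modular over such an extension, then so is $\rho$, by Theorem \ref{thm:known}(2); hence $\rho$ is modular over $F$. We may therefore assume that $[F:\Q]$ is even, that $\det\rhobar=\epsbar$, and that $\rhobar|_{G_{F_v}}$ is trivial for all $v|2$.

Let $S$ consist of the places above $2p$ and those where $\rhobar$ ramifies. Choose $F'/F$ as in Theorem \ref{thm:known}(1), split at $S$. Over $F'$, the representation $\rhobar$ occurs in a space of $\Fpbar$-valued automorphic forms with trivial central character, on the definite quaternion algebra split at all finite places. We may take the level to be the pro-$p$ Iwahori subgroup at each place above $p$, since a pro-$p$ group has invariants on every nonzero smooth mod $p$ representation. We take it small enough elsewhere that all stabilisers are trivial.

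An affine generic character of a pro-$p$ Iwahori subgroup has values in $\mu_p$, so it is trivial modulo $p$. Thus $\rhobar|_{G_{F'}}$ also comes from a form of weight $2$ on which these subgroups act by such characters. (Compare \cite[\S7]{Sch}.) The components of this form above $p$ are simple supercuspidal, and so have conductor exponent $3$ \cite{GR}.

At each $v\in S$ with $v\nmid2$, take the local component determined by this form at a place above $v$. At each $v|2$, take the local component consisting of extensions of $1$ by $\varepsilon$. Theorem \ref{thm:known}(3) gives a lift $\rho_0$ of $\rhobar$ on these components. It is potentially modular, hence generic at every place. So it satisfies the hypotheses of Proposition \ref{prop:key}, with $u_0$ any place above $p$. Thus $\rho_0$ is modular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By \cite[Proposition 5.3.2]{BLGGT}, the system has members with good reduction whose residue characteristic is arbitrarily large. Such a reduction is modular by Proposition \ref{prop:large}. If the residue characteristic is large enough, the member is modular by Theorem \ref{thm:known}(2).

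The system attached to an abelian variety of $\GL_2$-type over $F$ is regular and totally odd, and it is irreducible by Faltings's theorem. The system attached to a Hilbert newform stays irreducible over any totally real extension, as noted in the proof of Lemma \ref{lem:systems}.
\end{proof}

\section{The primes $2$, $3$ and $5$}\label{sec:small}

\subsection{}
In this section we finish the proof of Theorem \ref{thm:B}. By Lemma \ref{lem:systems} and Theorem \ref{thm:C}, potentially modular representations are modular. So it suffices to find a potentially modular lift of each totally odd $\rhobar$ with non-solvable image. Such lifts are constructed in \cite{Sno}, except when $p=2$ and for one projective image when $p=5$. We give an argument which covers all cases.

The input is the following finiteness statement. Its proof combines the use of one-dimensional primes in \cite{SW2} with a Kummer tower like that of \cite{KW}, and with ultraproducts as in \cite{Sch}.

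\begin{prop}\label{prop:finite}
Let $p$ be any prime and let $[F:\Q]$ be even. Let $\rho_0$ be modular of weight $2$ and determinant $\varepsilon$, and suppose that its reduction $\rhobar$ has non-solvable image. Let $S$ be a finite set of places containing those above $p\infty$, those where $\rho_0$ ramifies, and at least one more. Suppose that $\cO_{F,S}$ has class number one.

For finite $v\in S$, let $C_v$ be the closure of the local component through $\rho_0$. For $v|\infty$, let $C_v$ be the locus of lifts with trace $0$ and determinant $-1$. Let $R$ be the universal ring for deformations of $\rhobar$ which are unramified outside $S$ and lie on the $C_v$. Then $R$ is finite over $\cO$, and its $\Qpbar$-points are modular.
\end{prop}

\begin{proof}
The product of the $C_v$ is the spectrum of a complete local domain $B$ of dimension $1+3|S|$. Put $F_n=F(\mu_{p^n},(\cO_{F,S}^\times)^{1/p^n})$ and $F_\infty=\bigcup F_n$. Fix a nonprincipal ultrafilter on the positive integers.

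\emph{Step 1: auxiliary primes.} An \emph{auxiliary prime} is a sequence $(v_n)$ of places outside $S$, with $v_n$ split in $F_n$, together with an ordered pair $(\alpha,\beta)$ of distinct elements of $\Fpbar$ which are the eigenvalues of every $\rhobar(\Frob_{v_n})$. Let $Q$ be a finite set of auxiliary primes whose $n$th terms are distinct for each $n$. Write $Q_n$ for the set of $n$th terms.

Consider the deformations of $\rhobar$ which are unramified outside $S\cup Q_n$, are framed at $S$, and lie on the $C_v$. At each $v_n$ they split as $V_\alpha\oplus V_\beta$, and we require $V_\alpha$ to be unramified. We do not fix the global determinant. Let $R_n$ be the universal ring, and let $\cR_Q$ be the inverse limit over $j$ of the ultraproducts of the $R_n/\mathfrak m^j$.

Let $G_n$ be the Galois group over $F$ of the maximal pro-$p$ extension of $\overline F^{\ker\rhobar}(\mu_p)$ unramified outside $S\cup Q_n$. Its pro-$p$ part has a bounded number of generators. The same limit, formed with the Frattini filtration, gives a finitely generated profinite group $\Gamma_Q$. The ring $\cR_Q$ is the corresponding deformation ring of $\Gamma_Q$. If $Q\subset Q'$, then $\cR_Q$ is the quotient of $\cR_{Q'}$ by $|Q'|-|Q|$ elements.

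Take the standard presentation of $R_n$ over the local rings at $S\cup Q_n$. In it the number of generators minus the number of relations is at least $-h^0(\ad\rhobar(1))\ge-1$. In the limit, the local ring at an auxiliary prime is a power series ring in five variables, and we discard four framing variables there. Hence
\begin{equation}\label{eq:presentation}
\cR_Q=B[[x_1,\dots,x_g]]/(f_1,\dots,f_r),\qquad g-r\ge|Q|-1 .
\end{equation}

By the choice of $S$ and of the $v_n$, there is an abelian extension of $F$ with group $\Delta_n=(\Z/p^n)^{Q}$, split at $S$ and unramified outside $Q_n$, whose inertia groups are the factors. Consider forms of weight $2$ on the definite quaternion algebra, of a fixed sufficiently small level at $S$ and of level $U_1$ at $Q_n$, on which the centre acts through $\Delta_n$. Localise at $\rhobar$ and at the eigenvalues $\alpha$. The resulting modules are free over $\cO[\Delta_n]$, with coinvariants independent of $n$.

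Patching them gives a module which is finite free over a power series ring of dimension $4|S|+|Q|=\dim B+\delta$, where
\[
\delta=\delta_Q=|S|-1+|Q| .
\]
A component of its support through $\rho_0$ lies over $B$. So it is a closed subset of $\Spec\cR_Q$ of dimension $\dim B+\delta$. It suffices to find $Q$ for which $\Spec\cR_Q$ is irreducible of this dimension. Indeed, $\Spec\cR_Q$ then lies in the support, and so $\Spec R$ lies in the support of a space of classical forms.

\emph{Step 2: tangent spaces.} Let $N_Q\subset\Spec\cR_Q$ be the closed set where the matrix $(\partial f_i/\partial x_j)$ has rank less than $g-\delta$. This is the set where the tangent space relative to $B$ has dimension greater than $\delta$. For $Q\subset Q'$ we have $N_{Q'}\cap\Spec\cR_Q\subset N_Q$.

Let $z$ be a one-dimensional point of $\Spec\cR_Q$ of characteristic $p$ which does not lie in $\Spec\cR_\emptyset$. We claim that $z\notin N_{Q'}$ for some $Q'\supset Q$. Let $\K=\F((T))$ be the residue field of $z$, and $\rho_z$ its representation. Some inertia element at $Q$ has eigenvalues $1$ and a nontrivial principal unit. So the projective image of $\rho_z$ is infinite. It is also non-solvable, so it is Zariski dense in $\PGL_2$.

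Let $H_Q\subset H^1(\Gamma_Q,\ad\rho_z(1))$ consist of the classes whose restriction at each auxiliary prime is an unramified class with values in $\End(V_\alpha)(1)$. Apply the Greenberg--Wiles formula at level $n$ to a lattice in $\ad\rho_z$ modulo $T^m$, with zero local conditions at $S$. Divide the lengths by $m$ and let $m\to\infty$. We find that the relative tangent space at $z$ has dimension
\[
|Q|+\dim H_Q-h^0(\ad\rho_z(1)).
\]
Let $H_0$ be the image of the scalar classes $H^1(G_{F,S},\K(1))=\cO_{F,S}^\times\otimes\K$. Its dimension is at most $|S|-1+h^0(\K(1))$. So $z\notin N_Q$ if $H_Q\subset H_0$.

Suppose that $\kappa\in H_Q\smallsetminus H_0$. Let $\Gamma^1\subset\Gamma_Q$ be the subgroup acting trivially on $F_\infty$ and on $\rhobar$. It is normal with virtually solvable quotient, so $\rho_z(\Gamma^1)$ spans $M_2(\K)$. The group $\rhobar(G_{F_\infty})$ is non-solvable. So there is $\sigma\in\Gamma_Q$, trivial on $F_\infty$, such that $\rhobar(\sigma)$ has distinct eigenvalues.

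We show that $\tr(\kappa(\gamma)\rho_z(\gamma))\ne0$ for some $\gamma\in\sigma\Gamma^1$. If not, the algebra spanned by $((1+\epsilon\kappa)\rho_z)(\Gamma^1)$ in $M_2(\K[\epsilon]/\epsilon^2)$ is proper. It therefore maps isomorphically onto $M_2(\K)$. By the Skolem--Noether theorem, $\kappa|_{\Gamma^1}$ is a coboundary. So $\kappa$ is inflated from $H^1(\Gamma_Q/\Gamma^1,\K(1))$, and lies in $H_0$, a contradiction.

For such a $\gamma$, the matrix $\kappa(\gamma)$ has a nonzero diagonal entry in an eigenbasis of $\rho_z(\gamma)$. Let $\beta$ be the corresponding residual eigenvalue. By the Chebotarev theorem there is a new auxiliary prime $v$ whose Frobenius elements converge to $\gamma$. Then $H_{Q\cup\{v\}}$ is a subspace of $H_Q$ which does not contain $\kappa$. Repeating this proves the claim.

\emph{Step 3: irreducibility.} Choose $Q_0$ with $|Q_0|>\dim\cR_\emptyset+2$. Then choose $Q\supset Q_0$ for which $Y=N_Q\cap\Spec\cR_{Q_0}$ is minimal. By Step 2, the one-dimensional points of $Y$ of characteristic $p$ lie in $\Spec\cR_\emptyset$. So $\dim Y\le1+\dim\cR_\emptyset$, and
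\[
\dim N_Q\le\dim Y+|Q|-|Q_0|<|Q|-1 .
\]

To prove irreducibility we may replace $B$ by its normalisation. At a point outside $N_Q$, some $g-\delta$ of the $f_i$ have a nonzero Jacobian minor. They cut out a local ring which is flat over $B$ with regular fibres, and so is a normal domain. The local ring of $\cR_Q$ is a quotient of this domain. Hence a component of $\Spec\cR_Q$ of dimension at least $\dim B+\delta$ has exactly that dimension, and meets the other components only inside $N_Q$. Such a component exists by Step 1.

Suppose that there were another component. By \eqref{eq:presentation} and Grothendieck's connectedness theorem \cite[\S19.2]{BS}, our component would meet the union of the others in dimension at least $\dim B+g-r-1$. This exceeds $\dim N_Q$, a contradiction.
\end{proof}

\subsection{}
We now follow the lifting method of Khare and Wintenberger.

\begin{proof}[Proof of Theorem \ref{thm:B}]
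Let $\rhobar$ be totally odd with non-solvable image. For $v|p$, the representation $\rhobar|_{G_{F_v}}$ has a potentially semistable lift of weight $2$, whose determinant is $\varepsilon$ times a character of finite order. If it is irreducible, induce a suitable character of the unramified quadratic extension. If it is reducible, lift it to an extension of $\chi_2$ by $\varepsilon\chi_1$, with Teichm\"uller characters $\chi_i$. This is possible because $H^2(G_{F_v},\cO(\varepsilon\chi_1\chi_2^{-1}))$ is torsion-free.

Choose a totally even character $\psi$ of finite order such that $\varepsilon\psi$ lifts $\det\rhobar$ and restricts to these local determinants. Let $S$ be a finite set of places containing those above $p\infty$ and those where $\rhobar$ or $\psi$ ramifies. Consider the totally odd deformations of determinant $\varepsilon\psi$ which are unramified outside $S$, and which lie at each $v|p$ on a fixed potentially semistable component through the chosen lift. Their universal ring has dimension at least one \cite[Proposition 4.1.5]{Kis07}. Let $\rho$ be the representation at a one-dimensional point. We will show that it has characteristic zero and is potentially modular.

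After a solvable totally real base change, we may assume that $\psi=1$, and that $\rhobar$ is trivial at the finite places of $S$. We may also assume that at each such $v$, the point $\rho$ lies in the closure of one of the following sets of lifts of determinant $\varepsilon$:
\begin{itemize}
\item the unramified lifts, for $v\nmid p$;
\item the extensions of $1$ by $\varepsilon$;
\item the ordinary crystalline lifts of weight $2$, for $v|p$;
\item the non-ordinary crystalline lifts of weight $2$, for $v|p$.
\end{itemize}
Each of these closures is geometrically irreducible. For odd $p$ see \cite{Kis09a,Gee,Sno}, and for $p=2$ see \cite[\S2]{Kis09b} and \cite{KW}. We refer to them as the four types.

Choose a totally real field $E$ with a prime $\lambda|p$ whose residue field contains the matrix entries of $\rhobar$. Consider the polarised Hilbert--Blumenthal abelian varieties $X$ for $E$, with a symplectic isomorphism $X[\lambda]\cong\rhobar$ and an auxiliary $\mu_N$-level structure. They are classified by a smooth geometrically connected variety over $F$.

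Tensoring elliptic curves with $\cO_E$ gives points of this variety over each real completion. (For $p=2$, choose the sign of the discriminant according to whether complex conjugation acts trivially.) In the same way it has points with ordinary, supersingular or split multiplicative reduction over finite extensions of the $F_v$. Now apply the theorem of Moret-Bailly \cite{MB}, as in \cite{Tay}. It gives a totally real extension $F'$, linearly disjoint from $\overline F^{\ker\rhobar}$, and a point $X$ over $F'$ with the following reduction above $S$. It is split multiplicative where $\rho$ has the second type. Elsewhere it is good, and above $p$ it is ordinary or supersingular according to the type of $\rho$. By Theorem \ref{thm:C}, $X$ is modular.

We remove the ramification outside $S$ by the method of \cite{SW1}. After a solvable base change, $X$ is semistable, and $q_u\equiv1\pmod{p^2}$ at its bad places $u$ not above $S$. We may also assume that there is a definite quaternion algebra ramified at exactly those finite places above $S$ where $X$ is bad. Transfer to this algebra. Make the level small at an auxiliary place where the ratio of the eigenvalues of $\rhobar(\Frob)$ is not $q^{\pm1}$; every lift of $\rhobar$ is potentially unramified there.

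At each $u$, replace the trivial character of the Iwahori subgroup by $\theta(a/d)$, where $a,d$ are the diagonal entries and $\theta$ has order $p^2$. This does not change the space of forms modulo $p$. So we obtain a congruent eigenform, with the same $T_v$-eigenvalues modulo $p$ at the good places above $p$, which is a principal series at each $u$. After a further solvable base change, to $F''$ say, it gives a modular lift $\rho_0$ of determinant $\varepsilon$. This lift is unramified outside $S$, and has the same type as $\rho$ above $S$.

The types are irreducible, and $\rho_0$ lies on only one local component at each place. So $\rho|_{G_{F''}}$ is a point of the ring $R$ of Proposition \ref{prop:finite}, for a sufficiently large set of places. If $\rho$ had characteristic $p$, the finiteness of $R$ would force it to have finite image. Its traces would then be constant, which is impossible at a one-dimensional point. So $\rho$ has characteristic zero, and it is modular over $F''$. By Theorem \ref{thm:C} it is modular over the Galois closure of $F''$, and hence over $F$.
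\end{proof}

\section{Weight one forms}\label{sec:one}

\subsection{}
We end by returning to the question with which we began.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that $\rhobar$ has solvable image, or that $p=5$ and its projective image is $\PSL_2(\F_5)$. Then $\rhobar$ lifts to an Artin representation with the same kernel. In the first case this follows from the Fong--Swan theorem. In the second it follows from the two-dimensional complex representation of $\SL_2(\F_5)$. The lift is totally odd and unramified above $p$. By Theorem \ref{thm:B} and \cite[Theorem 2]{GK}, or by \cite{PS}, it comes from a newform of parallel weight one. The level of this newform is the Artin conductor, which is prime to $p$. Its reduction is the required form.

In the remaining cases $\rhobar(G_{F(\zeta_p)})$ is non-solvable, so it is irreducible. If $p=5$, its projective image is neither $\PSL_2(\F_5)$ nor $\PGL_2(\F_5)$, since the normaliser of either group in $\PGL_2(\overline\F_5)$ is $\PGL_2(\F_5)$. By Theorem \ref{thm:B}, $\rhobar$ is modular. A modular representation with these properties, which is unramified with distinct Frobenius eigenvalues at every $v|p$, comes from a mod $p$ form of parallel weight one and level prime to $p$. This is the main theorem of \cite{GK} if $p$ is unramified in $F$ (and of \cite{Gro} if $F=\Q$), and of \cite{Kas} in general.
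\end{proof}

\begin{thebibliography}{BLGGT14}

\bibitem[All14]{All14} P. Allen, \emph{Modularity of nearly ordinary 2-adic residually dihedral Galois representations}, Compos. Math. 150 (2014).

\bibitem[All16]{All16} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).

\bibitem[Ami75]{Ami} Y. Amice, \emph{Les nombres $p$-adiques}, Presses Universitaires de France, 1975.

\bibitem[BLGGT14]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BD14]{BD} C. Breuil and F. Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[BS98]{BS} M. Brodmann and R. Sharp, \emph{Local cohomology}, Cambridge University Press, 1998.

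\bibitem[BDJ10]{BDJ} K. Buzzard, F. Diamond and F. Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).

\bibitem[CEG+16]{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas and S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

\bibitem[DDW19]{DDW} S. Deo, M. Dimitrov and G. Wiese, \emph{Unramifiedness of weight one Hilbert Hecke algebras}, arXiv:1911.11196.

\bibitem[Die04]{Die04} L. Dieulefait, \emph{Existence of families of Galois representations and new cases of the Fontaine--Mazur conjecture}, J. Reine Angew. Math. 577 (2004).

\bibitem[Die26a]{Die26a} L. Dieulefait, \emph{How to facet a gemstone: from potential modularity to modularity lifting}, arXiv:2611.32569.

\bibitem[Die26b]{Die26b} L. Dieulefait, \emph{A modularity lifting theorem for crystalline representations of multiplicity-free weight}, arXiv:2612.01949.

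\bibitem[DP26]{DP} L. Dieulefait and A. Pacetti, \emph{Serre's conjectures for $\Q(\sqrt{13})$}, arXiv:2610.38884.

\bibitem[Gee06]{Gee} T. Gee, \emph{A modularity lifting theorem for weight two Hilbert modular forms}, Math. Res. Lett. 13 (2006); erratum, 16 (2009).

\bibitem[GK13]{GK} T. Gee and P. Kassaei, \emph{Companion forms in parallel weight one}, Compos. Math. 149 (2013); arXiv:1206.6631.

\bibitem[GKi14]{GKi} T. Gee and M. Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).

\bibitem[Gro90]{Gro} B. Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. 61 (1990).

\bibitem[GR10]{GR} B. Gross and M. Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).

\bibitem[Kas17]{Kas} P. Kassaei, \emph{Mod $p$ Hilbert modular forms of parallel weight one: the ramified case}, arXiv:1711.01680.

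\bibitem[KW09]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. 178 (2009).

\bibitem[Kis07]{Kis07} M. Kisin, \emph{Modularity of 2-dimensional Galois representations}, Current Developments in Mathematics 2005, International Press, 2007.

\bibitem[Kis08]{Kis08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09a]{Kis09a} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Kis09b]{Kis09b} M. Kisin, \emph{Modularity of 2-adic Barsotti--Tate representations}, Invent. Math. 178 (2009).

\bibitem[Kot88]{Kot} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[MB89]{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem[PS16]{PS} V. Pilloni and B. Stroh, \emph{Surconvergence, ramification et modularit\'e}, Ast\'erisque 382 (2016).

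\bibitem[Sch18]{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[SW01a]{SW1} C. Skinner and A. Wiles, \emph{Base change and a problem of Serre}, Duke Math. J. 107 (2001).

\bibitem[SW01b]{SW2} C. Skinner and A. Wiles, \emph{Nearly ordinary deformations of irreducible residual representations}, Ann. Fac. Sci. Toulouse Math. 10 (2001).

\bibitem[Sno09]{Sno} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.

\bibitem[Tay02]{Tay} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[TV16]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\end{thebibliography}

\end{document}
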